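# On the Iwasawa main conjecture for symplectic representations of GL(2n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a self-dual regular algebraic cuspidal automorphic representation of $\mathrm{GL}_{2n}(\mathbf A_{\mathbf Q})$ of symplectic type, ordinary at an odd prime $p$. Suppose that its $L$-function has a non-central critical value and that its Galois representation has large image. We prove the cyclotomic Iwasawa main conjecture for $\pi$ up to powers of $p$: Greenberg's Selmer group is cotorsion, and the $p$-adic $L$-function generates its characteristic ideal. This applies to all odd symmetric powers of newforms of even weight at least 4, and to the spin representation of $\mathrm{GSp}_4$. Both divisibilities come from Eisenstein congruences on $\mathrm U(n+1,n+1)$.

## 1. Introduction

Three conjectures govern the arithmetic of the critical values of an ordinary motive.

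(I) *Bloch–Kato:* a critical value vanishes exactly when a Selmer group is infinite.

(II) *Coates–Perrin-Riou/Panchishkin:* the critical values are interpolated by a $p$-adic measure.

(III) *The Iwasawa–Greenberg main conjecture* [Gre]: this measure generates the characteristic ideal of the Selmer group over the cyclotomic tower.

For regular algebraic symplectic cuspidal automorphic representations (*RASCARs*), Williams [Wil] constructed the measure in (II) over any number field. In this paper we use his measures over imaginary quadratic fields to prove (III) over $\mathbf Q$, up to powers of $p$.

### 1.1. Main result

Let $\pi$ be a RASCAR of $\mathrm{GL}_{2n}(\mathbf A_{\mathbf Q})$ such that $L(\pi,\wedge^2,s)$ has a pole at $s=1$. Let $\lambda$ be its weight and $N_\pi$ its conductor. Fix an odd prime $p\nmid N_\pi$ and $i_p:\mathbf C\cong\overline{\mathbf Q}_p$. Let $V$ be the Galois representation with $L(V,s)=L(\pi,s+\frac12)$. Let $T\subset V$ be a stable lattice over a $p$-adic integer ring $\mathcal O$ with uniformiser $\varpi$. We assume:

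- **(Reg)** $\lambda_n>\lambda_{n+1}$.
- **(Ord)** $\pi_p=\theta_1\times\dots\times\theta_{2n}$ with $v_p(\theta_i(p))=-(\lambda_i+n+\frac12-i)$.
- **(Im)** $T/\varpi$ is absolutely irreducible on $G_{\mathbf Q(\mu_{p^\infty})}$, and this group contains an element $\tau$ with $T/(\tau-1)T$ free of rank one.

Condition (Reg) is the weight condition of [Wil, Thm. B], and (Im) is the usual hypothesis in the theory of Euler systems. By (Ord), $V|_{G_{\mathbf Q_p}}$ is upper triangular, with diagonal characters $\nu_1,\dots,\nu_{2n}$. Let $V^+$ be the $n$-dimensional step of this flag.

Let $\Lambda=\mathcal O[[\mathrm{Gal}(\mathbf Q(\mu_{p^\infty})/\mathbf Q)]]$. Greenberg's Selmer group consists of the classes in $H^1(\mathbf Q(\mu_{p^\infty}),V/T)$ that are unramified away from $p$ and locally trivial modulo $V^+$ at $p$. Let $\mathcal X$ be its Pontryagin dual. Let $L_p(\pi)\in\Lambda[1/p]$ be the $p$-adic $L$-function of the ordinary refinement [AG, DJR, Wil].

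**Theorem A.** *Assume* (Reg), (Ord) *and* (Im). *Then $\mathcal X$ is a torsion $\Lambda$-module, and*
$$\mathrm{char}_\Lambda(\mathcal X)=\big(L_p(\pi)\big)\quad\text{in }\Lambda[1/p].$$

There is no condition on $\pi$ at the primes dividing $N_\pi$. We do not compare $\mu$-invariants, and we do not treat $\lambda_n=\lambda_{n+1}$.

The proof has four steps.

1. We apply Langlands' functional equation to holomorphic Klingen Eisenstein series on the unitary axis. It relates twists of two ordinary families through the ratio of Williams' measure at $\chi|\cdot|^{-1}$ and at $\chi$ (§4).
2. The twisting operator almost never kills an ordinary eigenform modulo $p$ (§3). So a pole of the ratio forces an Eisenstein congruence, and hence a Selmer class (§5).
3. This detects only the last zero in a string of integer shifts, and ignores multiplicities. We add tame variables in which the algebraic $p$-adic $L$-function becomes irreducible. A single analytic zero then forces the full equality (§§6–7.1).
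4. Twists of order $p$ with many ramified primes have such a zero, and by Ramsey's theorem they approximate the trivial twist (§7.2).

### 1.2. Applications

**Corollary B.** *Under the hypotheses of Theorem A, let $\chi$ be a critical Hecke character for $\pi$ of $p$-power conductor. Then*
$$L(\pi\otimes\chi,\tfrac12)\neq0\iff H^1_f(\mathbf Q,V\otimes\chi)=0.$$

**Corollary C.** *Let $f$ be a non-CM newform of even weight $k\geq4$ and trivial character, and let $n\geq1$. For all sufficiently large $p$ at which $f$ is ordinary, the conclusion of Theorem A holds for $\mathrm{Sym}^{2n-1}f$.*

For $n=2$, Theorem A gives the main conjecture for the spin representation of an ordinary Siegel eigenform of general type, trivial central character and weight $k_1>k_2\geq3$, provided (Im) holds.

### 1.3. Relation to the literature

For $n=1$ the main conjecture goes back to Kato [Kat] and Skinner–Urban [SU]. For $n=2$, Loeffler–Zerbes proved one inclusion under further hypotheses [LZ1, LZ2]. With a divisibility of Wan, they obtained equality for Hilbert modular forms over real quadratic fields [LZ3]. Euler systems for unitary groups are being developed by Sangiovanni Vincentelli and Skinner (see [BSV]). To our knowledge, apart from representations coming from $\mathrm{GL}_1$ or $\mathrm{GL}_2$ by induction, equality was not known for $n\geq2$, and neither inclusion was known for $n\geq3$.

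The closest work in general rank is Wan's [Wan]. He proves that a vanishing central value forces an infinite Selmer group, which is one implication of Corollary B. The idea of replacing Fourier–Jacobi computations by a $p$-adic functional equation is his. He uses it at points where one side is classical, and §3 lets us use it at all points.

Section 3 extends the argument of Serre [Ser] and Katz on the kernel of $q\,d/dq$. Section 5 follows Bellaïche–Chenevier [BC1]. The derivatives in §6 are those of Mazur–Tate [MT] and Kurihara [Kur], and we use Sweeting's ultraprimes [Swe]. That congruences can bound Selmer groups from above is a theme of Urban [Urb].

We use Mok's endoscopic classification for quasi-split unitary groups [Mok] as stated there.

## 2. Preliminaries

### 2.1. Notation

Frobenius elements are geometric. We identify algebraic Hecke characters with their $p$-adic avatars, so $|\cdot|$ is the cyclotomic character $\varepsilon$. We write $\gamma(s,\cdot)$ for Tate's gamma factor. A *branch* is a local factor $\mathcal O[[X]]$ of $\Lambda$. We enlarge $\mathcal O$ freely.

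The representation $V$ is symplectic with multiplier $\varepsilon$ [BC2]. It satisfies local-global compatibility, and $\pi$ is tempered [Car]. In particular no $\nu_i(p)$ is a root of unity.

Let $Q$ be a finite set of primes $q\nmid N_\pi$ with $q\equiv1\bmod p$. Let $\Delta_q$ be the maximal $p$-quotient of $(\mathbf Z/q)^\times$, with generator $1+y_q$. Put $\Delta_Q=\prod\Delta_q$, $y^Q=\prod y_q$ and $\Lambda_Q=\Lambda[\Delta_Q]$, with universal character $\Psi_Q$. For $q\in Q$ let
$$P_q=\det(1-\mathrm{Frob}_q\mid T\otimes\Psi_{Q\setminus q}).$$
*Bounded* means bounded as $Q$ varies with $|Q|$ fixed.

### 2.2. $p$-adic $L$-functions with tame level

Let $F$ be $\mathbf Q$, or an imaginary quadratic field $K$ of discriminant prime to $N_\pi$ in which $p$ and the primes of $Q$ split. Let $\mathrm{Gal}_p(F)$ be the ray class group of conductor $p^\infty$. We pull characters of $\Delta_Q$ back to $F$ by the norm.

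**Proposition 2.1.** *There are $\mathcal L_{F,Q}\in\mathcal O[[\mathrm{Gal}_p(F)\times\Delta_Q]]$ such that, whenever the infinity type of $\chi$ has all entries in $[-\lambda_n,\lambda_n]$,*
$$\mathcal L_{F,Q}(\chi)=\prod_{q\in Q}g_q(\chi)\cdot\prod_{v\mid p}\prod_{i\leq n}\gamma(\tfrac12,\theta_i\chi_v)^{-1}\cdot\frac{L^{(pQ)}(\pi_F\otimes\chi,\frac12)}{\Omega_{\chi_\infty}}.$$
*Here $\Omega_{\chi_\infty}\neq0$ is independent of $Q$, and $g_q\in\overline{\mathbf Z}_p[\Delta_q]^\times$ has augmentation $1$.*

*Proof.* For $Q=\emptyset$ this is [Wil, Thm. A], after rescaling and dividing by a Dirac measure.

Let $v\mid q\in Q$, and let $\varphi^\circ$ be the spherical vector. For $x\in M_n(\mathbf F_q)$ put $u(x)=\left(\begin{smallmatrix}1&x/q\\0&1\end{smallmatrix}\right)$ and
$$b(x)=q^{-n^2}\sum_{g\in\mathrm{GL}_n(\mathbf F_q)}\chi_v(\det g)^{-1}\,\mathbf e(-\mathrm{tr}(gx)/q),$$
where $\mathbf e$ is the additive character. The Shalika function of $\sum_xb(x)u(x)\varphi^\circ$ at $\mathrm{diag}(g,1)$ is $\chi_v(\det g)^{-1}\mathbf 1_{\mathrm{GL}_n(\mathbf Z_q)}(g)$. So its Friedberg–Jacquet integral $Z_v$ is $1$. Let $x_j$ have rank $j$ and stabiliser $H_j\subset\mathrm{GL}_n(\mathbf Z_q)^2$. Grouping the $x$ by rank gives
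$$\sum_jb(x_j)\,[\mathrm{GL}_n(\mathbf Z_q)^2:H_j]\,Z_v(u(x_j)\varphi^\circ)=1.$$

Apply the evaluation maps of [Wil, §§5–7] to the same ordinary class, using at each such $v$ the cycle of level $H_j$ translated by $u(x_j)$. The evaluation formula divides by the volume of the level. So the resulting measure has local factor $[\mathrm{GL}_n(\mathbf Z_q)^2:H_j]Z_v(u(x_j)\varphi^\circ)$. Its denominator is that of the class, independently of $Q$.

On $H_n$ we have $\det h_1\equiv\det h_2\bmod q$, so for $j=n$ the measure has a $\Delta_q$-variable. Moreover $b(x_n)$ is $\pm q^a$ times the $n$-th power of a Gauss sum of augmentation $1$. For $j<n$ there is no $\Delta_q$-variable, but $b(x_j)$ is a $\mathbf Z[1/q]$-multiple of the norm element of $\Delta_q$. So every product is well defined. Sum over $j$ and divide by the powers of Gauss sums. ∎

Write $\mathcal L_Q=\mathcal L_{\mathbf Q,Q}$, and $\mathcal L_Q^K$ for the same element for $\pi\otimes\varepsilon_K$. Comparing values at finite order characters gives
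$$\mathcal L_Q|_{y_q=0}=P_q\mathcal L_{Q\setminus q},\tag{2.1}$$
$$\mathcal L_{K,Q}\mapsto\text{const}\cdot\mathcal L_Q\mathcal L^K_Q\ \text{ in }\Lambda_Q,\qquad\big(y^Q\mathcal L_Q(\chi^{-1})\big)=\big(y^Q\mathcal L_Q(\chi)\big).\tag{2.2}$$
The constant is non-zero and depends only on the branch. The last identity is the functional equation, since the tame Gauss sums are units. By (Reg), $s=\frac32$ is critical, and the $L$-values there are non-zero. So every tame twist of these functions is non-zero on every branch.

### 2.3. Selmer complexes

Let $C_Q$ be the Selmer complex [Nek] of $T\otimes\Psi_Q$ with the following local conditions:

- $R\Gamma(\mathbf Q_p,T^+\otimes\Psi_Q)$ at $p$;
- the complex $\mathrm{Frob}_v-1$ on $T^{I_v}\otimes\Psi_Q$ at $v\mid N_\pi$;
- $0$ at $q\in Q$.

Since $T/\varpi$ is irreducible and $\dim V^+=n$, the complex is represented by a square matrix of bounded size, in degrees 1 and 2. Let $\mathcal F_Q$ be its determinant. There are exact triangles
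$$C_Q|_{y_q=0}\to C_{Q\setminus q}\to[T\otimes\Psi_{Q\setminus q}\xrightarrow{1-\mathrm{Frob}_q}T\otimes\Psi_{Q\setminus q}].\tag{2.3}$$
By compactness we can choose bases of the determinant lines compatible with all of these. Then the $\mathcal F_Q$ also satisfy (2.1). Put $\mathcal F_{K,Q}=\mathcal F_Q\mathcal F_Q^K$.

By Poitou–Tate duality, $H^2(C_\emptyset)[1/p]\cong\mathcal X[1/p]$. This holds up to the involution of $\Lambda$, which is harmless by (2.2). So we must prove that $\mathcal L_\emptyset$ and $\mathcal F_\emptyset$ generate the same ideal of $\Lambda[1/p]$.

### 2.4. The auxiliary twist

Until §7.2, fix a character $\eta$ of order $p$ and conductor $N_\eta$ prime to $pN_\pi$. We add the primes dividing $N_\eta$ to $Q$, specialise their variables to $\eta$, and drop them from the notation. So the universal character is now $\chi=\eta\Psi_Q$. We write $\mathcal L=\mathcal L_\emptyset$ and $\mathcal F=\mathcal F_\emptyset$.

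Over $K$ put $\chi'=\chi^{-c}\varepsilon$. On the cyclotomic line this is $\chi^{-1}\varepsilon$. Expressions such as $\mathcal F_Q(\chi')$ use the element attached to $\eta^{-1}$.

Let $\mathcal Z_Q(\chi)$ be the Kubota–Leopoldt element interpolating $L^{(pN_\eta Q)}(\chi|_{\mathbf A_{\mathbf Q}},-1)$. It satisfies (2.1) with its own Euler factors. On the cyclotomic line it is the determinant of
$$R\Gamma_c(\mathbf Z[1/pN_\eta Q],\chi^2\varepsilon^{-1}).\tag{2.4}$$
This is the theorem of Mazur–Wiles and Ferrero–Washington, in the equivariant form of [Kak].

The complex (2.4) has the shape $\Lambda_Q^a\to\Lambda_Q^{a+1}\to\Lambda_Q$. As $\eta^2\neq1$, the last map has $p$ in its image. Up to a unit, $p\mathcal Z_Q$ is the determinant of the first map with a preimage of $p$ adjoined. Hence $p\mathcal Z_Q$ is integral, and it kills $H^1$ of (2.4) tensored with any module.

### 2.5. Auxiliary fields

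Fix a union $\mathbf D$ of closed discs, one in each branch, stable under inversion and under twisting by $\varepsilon$. Take it large enough to contain the zeros of $\mathcal L$, and those of $\mathcal F$ on the branches where $\mathcal F\neq0$.

Let $K=\mathbf Q(\sqrt{-\ell})$, and let $\mathfrak l$ be the prime above $\ell$. An *$\ell$-factor* is a product of elements $1-b\chi(\mathfrak l)^j$. Here $j\in\{\pm1,\pm2\}$, and $b$ is $\pm\ell^i$ or $\pm\ell^i$ times an eigenvalue of $\mathrm{Frob}_\ell$ on $V$. The symbol $d_\ell$ always denotes an $\ell$-factor whose shape is independent of $Q$.

**Lemma 2.2.** *For infinitely many primes $\ell\equiv-1\bmod8$, every prime dividing $pN_\pi N_\eta$ splits in $K$, and no $\ell$-factor vanishes on $\mathbf D$.*

*Proof.* Let $z$ be a square in an inertia group above $N_\eta$, with $\eta(z)\neq1$. Take $\mathrm{Frob}_\ell$ close to $zc$. Then $-\ell$ is a square modulo $8pN_\pi N_\eta$. Also $b\chi(\mathfrak l)^j$ is uniformly close on $\mathbf D$ to $\pm\eta(z)^j\neq1$. ∎

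In §§3–5 we fix such a field $K$, and assume the primes of $Q$ split in it.

## 3. Ordinary forms modulo $p$

### 3.1. $p$-adic forms

Let $m=n+1$ and $G=\mathrm U(m,m)$, with Siegel parabolic $S=MN_S$. Identify $G(\mathbf Q_p)$ with $\mathrm{GL}_{2m}(\mathbf Q_p)$ through the prime $\mathfrak p$ given by $i_p$. Let $N$ be the upper unipotent group, and $N'$ the unipotent radical of type $(n,2,n)$. A subscript $M$ denotes intersection with $M$. Let $\alpha$ be the middle simple root.

A $p$-adic form is an $N_M(\mathbf Z_p)$-invariant function on the Igusa tower $\mathrm{Ig}$. We use the following facts from [Hid1, Hid2].

- Holomorphic forms fixed by $N(\mathbf Z_p)$ give $p$-adic forms.
- A $p$-adic form $F$ has Fourier coefficients $a(\beta,g;F)$, for hermitian $\beta\geq0$ and $g\in G(\mathbf A_f^p)\times M(\mathbf Q_p)$. Those with $g_p\in M(\mathbf Z_p)$ detect integrality, and those among them with $\beta$ singular detect cuspidality.
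- The dual of the ordinary cusp forms with coefficients in $\mathbf Q_p/\mathbf Z_p$ is finite projective over the weight algebra. In sufficiently regular weights it specialises to classical cusp forms.

Let $U$ and $U_S$ be the normalised Hecke operators of $t_p=\mathrm{diag}(p^21_n,p,p,1_n)$ and $\mathrm{diag}(p1_m,1_m)$. Write $\beta[g]\in M_m(\mathbf Q_p)$ for the transform of $\beta$ by $g_p$, and $\beta[g]_\alpha$ for the entry paired with $\alpha$. For a function $\xi$ on $\mathbf Z/p^j$, define
$$a(\beta,g;\Theta_{\xi,j}F)=\sum_{u\in N'_M(\mathbf Z_p)/t_p^jN'_M(\mathbf Z_p)t_p^{-j}}\xi(\beta[gu]_\alpha)\,a(\beta,gut_p^j;F)$$
if $\beta[g]$ is integral, and $0$ otherwise.

This operator averages over the root group of $\alpha$ against $\hat\xi$, applies $t_p^j$, and takes the normalised trace to $N'(\mathbf Z_p)$. The formula shows that it preserves integrality and that $U\Theta_{\xi,j}=\Theta_{\xi,j}U=\Theta_{\xi,j+1}$. On the Jacquet module for $N'$, it is $U^j$ times multiplication by $\xi$ in the Kirillov model of the middle $\mathrm{GL}_2$. Put $\Theta=\Theta_{\omega,1}$, where $\omega$ is the Teichmüller character extended by zero.

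### 3.2. The kernel of $\Theta$

**Proposition 3.1.** *Let $\mathcal E$ be a finite-dimensional space of $p$-adic forms over $\overline{\mathbf F}_p$, stable under the diamond operators, on which $U$ and $U_S$ act invertibly. If $\Theta\mathcal E=0$, then $U_S^2=U$ on $\mathcal E$, and $\alpha^\vee(1+p\mathbf Z_p)$ acts trivially on $\mathcal E$.*

*Proof.* *Step 1: a partial compactification.* Let $\mathcal G$ be the $\mathfrak p$-divisible group of the universal abelian scheme over the special fibre of the Shimura variety. Let $Y$ parametrise an embedding $\mu_{p^\infty}^n\hookrightarrow\mathcal G$ and a surjection $\mathcal G\to(\mathbf Q_p/\mathbf Z_p)^n$, with kernel $\mathcal G^0$. It is pro-étale over the special fibre.

The group $\mathcal H=\mathcal G^0/\mu_{p^\infty}^n$ has height 2 and dimension 1. Let $Z\subset Y$ be the divisor where it is supersingular. Then $\mathrm{Ig}/N'_M(\mathbf Z_p)$ is the Igusa tower of $\mathcal H$ over $Y\setminus Z$. By Igusa irreducibility [Hid2], $Y$ is connected over each component of the Shimura variety. Each component has points of $p$-rank $n$, so each component of $Y$ meets $Z$.

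Define $\varphi_t,\varphi_S:Y\to Y$ by dividing $\mathcal G$ by $\mu_{p^2}^n+\mathcal G^0[p]$ and by the kernel of Frobenius, respectively. These maps are finite flat, commute, and lift to the Igusa tower. The first preserves $\mathcal H$, and the second is Frobenius up to an isomorphism. On $Z$ the square of Frobenius on $\mathcal H$ has kernel $\mathcal H[p]$. Therefore
$$\varphi_S^2=\varphi_t\quad\text{on }Z.\tag{3.1}$$

*Step 2: differential forms.* Let $q_\gamma$ be the Serre–Tate coordinates, indexed by the roots in $N_S$. Put $\Upsilon=\bigwedge_\gamma d\log q_\gamma$. The form $\vartheta=d\log q_\alpha$ is the Kodaira–Spencer form of $\mathcal H$. Under $F\mapsto F\Upsilon$, the operators $U,U_S$ become the traces $\mathrm{Tr}_t,\mathrm{Tr}_S$ on top forms along $\varphi_t,\varphi_S$.

Write locally $F\Upsilon=\vartheta\wedge\Phi$. Another choice of $\Phi$ changes $d\Phi$ by a form $\vartheta\wedge d\Xi$. This is killed by $\mathrm{Tr}_t$, because $\varphi_t$ raises each $q_\gamma$ with $\gamma\neq\alpha$ to a $p$-th power. Taking $\Phi=\pm F\bigwedge_{\gamma\neq\alpha}d\log q_\gamma$ gives $\mathrm{Tr}_t(d\Phi)=\Theta(F)\Upsilon$. So for $F\in\mathcal E$,
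$$\mathrm{Tr}_t(d\Phi)=0.\tag{3.2}$$
These identities are linear over $p$-th powers, so they persist after completion.

*Step 3: orders of poles.* Normalise $Y$ in a finite layer of the Igusa tower of $\mathcal H$ over which $\mathcal E$ is defined. The map from deformations of $\mathcal G$ to deformations of $\mathcal H$ has a section, so it is smooth. Hence the completed local ring at a point above $Z$ is a power series ring over $\overline{\mathbf F}_p[[s]]$, the totally ramified Igusa extension of the deformation ring of $\mathcal H$. We choose $s$ at the image points so that $\varphi_t^*s=s$ and $\varphi_S^*s=s^p$.

Let $v(F)$ be the least order in $s$ of the relative top form $\Phi$, over all these points. It is finite for $F\neq0$ by Step 1, and takes finitely many values on $\mathcal E\setminus0$. Clearly $v(UF)\geq v(F)$. Since $U$ is bijective on $\mathcal E$, equality holds.

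Let $a=v(F)$ and $\Phi=s^a\Phi_0$. Then no power of $\mathrm{Tr}_t$ kills $\Phi_0|_{s=0}$. The leading term of (3.2) shows that $p\mid a$, and then $\mathrm{Tr}_t(d\Phi_0)=0$. For $0\leq i<p-1$ we have
$$(i+1)s^ids\wedge\Phi_0=d(s^{i+1}\Phi_0)-s^{i+1}d\Phi_0.$$
The first term is killed by the Cartier operator $\mathrm{Tr}_S$, and the second by $\mathrm{Tr}_t$.

Write $\vartheta=\sum_{i=0}^{p-1}b_i(s^p)s^ids$. As $\vartheta$ is fixed by the Cartier operator, $b_{p-1}(s)ds=\vartheta$ at the image point. We obtain
$$\mathrm{Tr}_t\mathrm{Tr}_S(\vartheta\wedge\Phi)=s^{a/p}\,\vartheta\wedge\Phi_1,\qquad\Phi_1|_{s=0}=\mathrm{Tr}_t\mathrm{Tr}_S(\Phi_0|_{s=0}),\tag{3.3}$$
with $\Phi_1$ regular. By (3.1), $\mathrm{Tr}_S(\Phi_1|_{s=0})=\mathrm{Tr}_t^2(\Phi_0|_{s=0})\neq0$. Thus $v(UU_SF)=v(F)/p$. Since $v$ takes finitely many values, it is identically zero.

So $F\mapsto\Phi|_{s=0}$ is injective on $\mathcal E$. By (3.3) it carries $U,U_S$ to the traces on the divisor, and (3.1) gives $U_S^2=U$. Finally $\alpha^\vee(1+p\mathbf Z_p)$ fixes $Y$, $\Upsilon$ and $\vartheta$, and acts on $\overline{\mathbf F}_p[[s]]$ through inertia. It therefore acts trivially on $\Phi|_{s=0}$. ∎

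## 4. Eisenstein series

The base change $\pi_K$ is cuspidal and conjugate symplectic. By [Mok] it descends to a cuspidal representation $\sigma$ of $\mathrm U(n,n)$, holomorphic discrete series at infinity and unramified away from $N_\pi\ell$. Fix a holomorphic $\phi=\otimes\phi_v\in\sigma$ that is ordinary at $p$, new at $N_\pi$, and spherical away from $pN_\pi\ell$.

Let $A=\mathcal O[[\mathrm{Gal}_p(K)\times\Delta_Q]]$. Let $\mathfrak X$ be the set of its characters of infinity type $(1,0)$, multiplied by $\eta$. Write $\chi\in\mathfrak X$ as $\psi|\cdot|^{1/2}$ with $\psi$ unitary. Then $\chi'=\psi'|\cdot|^{1/2}$ with $\psi'=\psi^{-c}$. By (Reg), Proposition 2.1 applies to both $\chi$ and $\chi\varepsilon^{-1}$. The character $\psi_{\mathbf Q}=\psi|_{\mathbf A_{\mathbf Q}}$ is odd of finite order, and its tame part is even. So it is ramified at $p$.

Let $P\subset G$ be the Klingen parabolic, and $I(\psi)=\mathrm{Ind}_P^G(\psi\otimes\sigma)$. Let $\mathcal M:I(\psi)\to I(\psi')$ be the intertwining operator. On the unitary axis the Eisenstein series $E(f)$ has no pole. Its constant term is $f+\mathcal Mf$, and $E(f)=E(\mathcal Mf)$.

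### 4.1. Local data at $\infty$ and $p$

By (Reg), the parameter $\pm\frac12$ of $\psi_\infty$ lies strictly inside the middle gap of the parameter of $\sigma_\infty$. So $I(\psi)_\infty$ contains a holomorphic limit of discrete series [KZ]. We take its lowest weight vector, on which $\mathcal M_\infty$ is a fixed non-zero scalar.

At $p$ we have $I(\psi)_p=\psi_1\times\pi_p\times\psi_2$, where $\psi_1=\psi_{\mathfrak p}$ and $\psi_2=\psi_{\bar{\mathfrak p}}^{-1}$. Passing to $\psi'$ exchanges $\psi_1$ and $\psi_2$. The $2m$ inducing characters are unitary and distinct. So each ordering of them determines a line of $N(\mathbf Z_p)$-invariant Hecke eigenvectors. Exactly two orderings are ordinary:
$$(\theta_1,\dots,\theta_n,\psi_1,\psi_2,\theta_{n+1},\dots,\theta_{2n})\quad\text{and}\quad(\theta_1,\dots,\theta_n,\psi_2,\psi_1,\theta_{n+1},\dots,\theta_{2n}).$$
Let $f_\psi$ and $\tilde f_\psi$ be corresponding eigenvectors, with the same Jacquet–Whittaker integral $\mathrm{Wh}$. Let $w\in M(\mathbf Z_p)$ be the permutation moving the first and last coordinates to the middle.

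**Lemma 4.1.** (i) *The function $\tilde f_\psi$ vanishes on $M(\mathbf Z_p)$. The restriction of $f_\psi$ to $M(\mathbf Z_p)$ is supported on $PwN(\mathbf Z_p)$, and we may normalise it by $f_\psi(w)=\phi_p$.*

(ii) *$\mathcal M_pf_\psi$ is a multiple of $\tilde f_{\psi'}$, and*
$$\mathcal M_p\tilde f_\psi=\pm\gamma(1,\psi_1/\psi_2)\prod_{v\mid p}\prod_{i\leq n}\frac{\gamma(1,\theta_i\psi_v)}{\gamma(0,\theta_i\psi_v)}\cdot f_{\psi'},$$
*with a sign depending only on $\psi_1(-1)$ and $\psi_2(-1)$.*

(iii) *For large $j$, $\Theta_{\omega,j}\tilde f_\psi=\Theta_{\omega\psi_2/\psi_1,j}f_\psi$.*

*Proof.* (i) Restriction to the closed set $PS$ commutes with the Hecke operators. By the geometric lemma, the orderings that survive have $\psi_1$ in the first $m$ places and $\psi_2$ in the last $m$. This excludes $\tilde f_\psi$. The ordering of $f_\psi$ belongs to the open cell of $PS$, which is the cell of $w$.

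In the principal series induced from the reverse of that ordering, the eigenvector is the characteristic function $f_0$ of $N(\mathbf Z_p)$ in the big cell. It has $\mathrm{Wh}(f_0)=1$. Intertwine $f_0$ to $\psi_1\times\theta_{2n}\times\dots\times\theta_1\times\psi_2$. On the cell of $w$ the intertwining integral runs over integral points only. The image is supported there on $PwN(\mathbf Z_p)$, with value $\phi_p$ at $w$. We take it as $f_\psi$.

(ii) Intertwining $\mu_1\times\mu_2$ to $\mu_2\times\mu_1$ multiplies $\mathrm{Wh}$ by $\pm\gamma(0,\mu_1/\mu_2)^{-1}=\pm\gamma(1,\mu_2/\mu_1)$ [Sha]. Since $\theta_i\theta_{2n+1-i}=1$, the construction in (i) gives
$$\mathrm{Wh}(f_\psi)=\pm\gamma(1,\psi_1/\psi_2)\prod_{i\leq n}\gamma(1,\theta_i\psi_1)\gamma(1,\theta_i/\psi_2).$$
The operator $\mathcal M_p$ preserves orderings. It divides $\mathrm{Wh}$ by $\pm\gamma(0,\psi_1/\psi_2)\prod_{i\leq2n}\gamma(0,\theta_i\psi_1)\gamma(0,\theta_i/\psi_2)$. Now compare $\mathrm{Wh}(\mathcal M_p\tilde f_\psi)$ with $\mathrm{Wh}(f_{\psi'})$.

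(iii) Both sides are $U$-eigenvectors with the same non-zero eigenvalue. So we may compare them in the Jacquet module for $N'$. There $f_\psi$ and $\tilde f_\psi$ differ only in the factor $\psi_1\times\psi_2$. Their Kirillov functions are $\psi_i(a)|a|^{1/2}\mathbf 1_{\mathbf Z_p}(a)$ for $i=1,2$, up to a scalar. The scalars agree because the Whittaker integrals do [CS, §6]. ∎

### 4.2. Local data away from $p$

At $v\nmid pN_\pi N_\eta\ell Q$ we take spherical vectors.

At $v\mid N_\pi$ we take the newvector. It is supported on one double coset, where its value is $\phi_v$. We claim that the normalised intertwining operator multiplies it by a monomial in the unramified parameters.

It suffices to treat $|\cdot|^s\times\rho$ with $\rho$ tempered. The normalised operator is holomorphic for $\mathrm{Re}(s)\geq0$ and invertible for $\mathrm{Re}(s)=0$ [MW]. For $\mathrm{Re}(s)>0$ its image is the Langlands quotient. Any other constituent arises by joining $|\cdot|^s$ to an unramified segment. It has larger conductor, so it cannot contain the newvector [AKY, Thm. 1.1]. The scalar is thus finite and non-zero for $\mathrm{Re}(s)\geq0$. By the functional equation this holds for all $s$, which proves the claim.

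At $v\mid N_\eta\ell Q$ we take the section supported on a small compact open subgroup of $N_P$ in the big cell, with value $\phi_v$. Then $\mathcal M_vf_v(1)$ is $\phi_v$ times a volume prime to $p$.

For any $g$, the integral $\mathcal M_vf_v(g)$ expands as a Laurent series in the values of $\chi$ at uniformisers. Its coefficients are $\mathcal O[\Delta_Q]$-linear combinations of translates of $\phi_v$. For $v\neq\ell$ it is a Laurent polynomial whenever $\chi_v$ is ramified, since the operator then has no poles. For $v=\ell$, the representation $\sigma_\ell$ embeds in an unramified principal series, and factoring into rank one operators shows that an $\ell$-factor clears the poles. So $y^Qd_\ell\bigotimes_{v\mid N_\eta\ell Q}\mathcal M_vf_v$ has integral values.

### 4.3. The functional equation

Let $A_r$ be the quotient of $A$ cut out by the $\chi\in\mathfrak X$ of level $p^r$. A function on $\mathfrak X$ is *integral* if it comes from $A_r\otimes\overline{\mathbf Z}_p$ for every $r$.

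A *family of type $\chi$* is a collection of holomorphic Eisenstein series from $I(\psi)$, for $\chi\in\mathfrak X$, with integral singular Fourier coefficients. We require a fixed tame level, the component $f_\psi$ at $p$, newvectors at $N_\pi$, and spherical vectors away from $pN_\pi N_\eta\ell Q$.

**Proposition 4.2.** *There are families $E$ of type $\chi$ and $E'$ of type $\chi'$ with the following properties.*

(i) *Some singular coefficient of $E'$ is $y^Qd_\ell$ times a unit and a fixed non-zero constant.*

(ii) *For a bounded $C$, an integral function $h$, and $j\geq r$, we have on characters of level $p^r$*
$$p^Cd_\ell\,\mathcal Z_Q(\chi)\,\mathcal L_{K,Q}(\chi\varepsilon^{-1})\cdot\Theta_{\omega,j}E'=h\,\mathcal L_{K,Q}(\chi)\cdot\Theta_{\omega\psi_2/\psi_1,j}E.$$

*Proof.* Let $f$ be the product of the local sections above, and let $\tilde f$ be the same product with $\tilde f_\psi$ at $p$. Let $f'\in I(\psi')$ have the component $f_{\psi'}$ at $p$, the component $y^Qd_\ell\bigotimes\mathcal M_vf_v$ at $N_\eta\ell Q$, and the standard vectors elsewhere. Put $E=E(f)$ and $E'=E(f')$.

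Singular coefficients are Fourier coefficients of constant terms along $P$. By Lemma 4.1(i) and (ii), for $g_p\in M(\mathbf Z_p)$ these constant terms are $f(g)$ and $f'(g)$. They are $A$-linear combinations of translates of $\phi$ by prime-to-$p$ elements and by the Igusa group of $\mathrm U(n,n)$. Such translates have the same denominator as $\phi$. After a fixed rescaling we therefore have families, and (i) holds.

Both sides of (ii) will be divisible by $y^Q$, so we may assume $\chi$ is ramified at every prime of $Q$. Langlands' functional equation gives $y^Qd_\ell E(\tilde f)=c(\chi)E'$. Up to a unit and a fixed constant, $c(\chi)$ is the scalar of Lemma 4.1(ii) times
$$\frac{L(\pi_K\otimes\psi,0)L(\psi_{\mathbf Q},0)}{L(\pi_K\otimes\psi,1)L(\psi_{\mathbf Q},1)},$$
with the Euler factors at $pN_\eta\ell Q$ removed. By Proposition 2.1 and the functional equation of $L(\psi_{\mathbf Q},s)$, it is therefore
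$$\frac{\mathcal L_{K,Q}(\chi\varepsilon^{-1})\,\mathcal Z_Q(\chi)}{\mathcal L_{K,Q}(\chi)\,\mathcal Z_Q(\chi')}$$
times a unit, a fixed constant and a ratio of $\ell$-factors. Clear denominators and apply Lemma 4.1(iii). ∎

## 5. The Eisenstein ideal

Let $\mathbf H$ be generated over the weight algebra by the Hecke operators at $p$ and at the good split primes. Let $\mathbf T$ be its image on ordinary cusp forms of our tame level. A family of type $\chi$ defines a homomorphism $\mathbf H\to A$. Let $J\subset A$ be the ideal generated by the image of $\ker(\mathbf H\to\mathbf T)$. Define $J'$ in the same way for type $\chi'$.

**Lemma 5.1.** *If $a\in J$, then $aE$ is integral. If $a'\in J'$, then $a'E'$ is integral.*

*Proof.* Modulo integral forms, $E$ is an ordinary cuspidal eigenform with coefficients in $A_r\otimes\overline{\mathbf Q}_p/\overline{\mathbf Z}_p$. So it is killed by $\ker(\mathbf H\to\mathbf T)$. The same applies to $E'$. ∎

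Fix $g\in G_{\mathbf Q_p}$ with the $\nu_i(g)$ distinct. On the cyclotomic line put
$$d_p=(\chi(g)-\chi'(g))\prod_i(\chi(g)-\nu_i(g))(\chi'(g)-\nu_i(g)).$$

**Proposition 5.2.** *For a bounded $k$, the image of $J$ in $\Lambda_Q$ contains*
$$\big(p^2\,y^Qd_\ell d_p\,\mathcal F_{K,Q}(\chi)\,\mathcal Z_Q(\chi')\big)^k.$$
*The same holds for $J'$, with $\chi$ and $\chi'$ exchanged.*

*Proof.* Work on one branch. Let $B=\Lambda_Q/J$, and localise $\mathbf T$ accordingly.

*Step 1: extensions.* The algebra $\mathbf T$ is reduced, and classical points of very regular weight are dense in it. Their Galois representations are pure, regular and ordinary, and satisfy local-global compatibility [Mok, Car, Ger]. They glue to a determinant of $G_K$ over $\mathbf T$, which becomes $T\oplus\chi\oplus\chi'$ over $B$. This is residually multiplicity free, since $\chi/\chi'$ is residually an odd power of $\varepsilon$.

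By [BC1, §§1.4–1.5] and [ANT, §2], the faithful quotient $\mathcal R$ of $\mathbf T[G_K]$ is a generalised matrix algebra. Index its blocks $T,\chi,\chi'$ by $0,1,2$, with idempotents $e_i$ and modules $A_{ij}\subset\mathrm{Frac}(\mathbf T)$. The products $A_{ij}A_{ji}$ with $i\neq j$ vanish in $B$. The $A_{ij}$ have a bounded number of generators, since the residual Ext groups have bounded dimension.

Put $M_0=(A_{01}/A_{02}A_{21})\otimes B$ and $M_2=(A_{21}/A_{20}A_{01})\otimes B$. Quotients of $\mathcal Re_1\otimes B$ give extensions of $B(\chi)$, with classes
$$c_0\in H^1(K,T\otimes\chi^{-1}\otimes M_0),\qquad c_2\in H^1(K,\chi'\chi^{-1}\otimes M_2).$$
An element of $B$ that kills $c_i$ kills $M_i$.

*Step 2: the primes above $p$.* Let $\rho_1,\dots,\rho_{2m}$ be the ordinary characters. Over $B$ they become $\nu_1,\dots,\nu_n,\chi,\chi',\nu_{n+1},\dots,\nu_{2n}$. By density, $\prod_j(g_j-\rho_j(g_j))=0$ in $\mathcal R$ for all $g_j$ in the decomposition group.

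Put $e'=\prod_{j>m}(g-\rho_j(g))e_1$. Its image in $B(\chi)$ divides $d_p$. For every $h$, the element $(h-\chi(h))e'$ is killed by $\prod_{i\leq n}(g-\nu_i(g))$. This operator is invertible on $V/V^+$, and acts on $\chi'$ by a divisor of $d_p$. So, after multiplication by fixed powers of $p$ and $d_p$, the class $c_0$ is locally trivial modulo $T^+$, and $c_2$ is locally trivial.

*Step 3: the other primes.* Let $v\mid N_\pi$. Let $\iota$ generate the pro-$p$ quotient of $I_v$, and let $e$ be the idempotent averaging over the kernel. Put $\mathsf X=1-e\iota\in\mathcal R$. At a classical point the conductor is at most that of $V$, and the Swan conductors agree. So the rank of $\mathsf X$ is at most its rank $r_0$ on $V$, and all its minors of size $r_0+1$ vanish.

Let $\delta\neq0$ be a minor of size $r_0$ of $\mathsf X$ on $T$. Expand the minors obtained by adding the column of $\chi$ and any row. This gives $u\in e_0\mathcal Re_1\otimes B$ with $\mathsf X(\delta e_1-u)=0$. Hence $\delta c_0$ and $\delta c_2$ are unramified at $v$.

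At $\mathfrak l$, multiplication by an $\ell$-factor makes both classes unramified. At the primes dividing $N_\eta Q$, the local cohomology of $\chi'\chi^{-1}\otimes M_2$ is killed by $(py^Q)^2$.

*Step 4: descent to $\mathbf Q$.* The class $c_0$ splits into classes for $T$ and $T\otimes\varepsilon_K$. After the multiplications above, they lie in the dual Selmer groups of the complexes of §2.3. So they are killed by $\mathcal F_{K,Q}$.

The anti-involution $h\mapsto\varepsilon(h)ch^{-1}c$ acts on $\mathcal R$, and we may assume it exchanges $e_1$ and $e_2$ [BC1, §1.8]. The polarisations at classical points are symmetric [BC2], so it acts trivially on $A_{21}$. For $b(h)=e_2he_1\in M_2$ this gives $b(h)=\varepsilon(h)b(ch^{-1}c)=-b(chc)$. So $c_2$ descends to the odd character $\chi^{-2}\varepsilon=\chi'^2\varepsilon^{-1}$ of $G_{\mathbf Q}$. After the multiplications above it is killed by $p\mathcal Z_Q(\chi')$, by §2.4.

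Thus a bounded power $a$ of $p^2y^Qd_\ell d_p\mathcal F_{K,Q}\mathcal Z_Q(\chi')$ kills $M_0$ and $M_2$. Since $A_{02}A_{20}$ vanishes in $B$, the element $a^2$ kills $A_{01}\otimes B$ and $A_{21}\otimes B$.

*Step 5: conclusion.* Let $\mathcal I=A_{10}A_{01}+A_{12}A_{21}$. Suppose it lies in a minimal prime. Then some classical representation contains a character $\rho$ lifting $\bar\chi$, and hence also $\rho^{-c}\varepsilon\neq\rho$. By purity these have the same Hodge–Tate weights, which contradicts regularity.

So $\mathcal I$ is faithful, and its Fitting ideal is zero. Therefore the Fitting ideal of $\mathcal I\otimes B$ is zero. This module is killed by $a^2$ and has a bounded number of generators. So a bounded power of $a$ vanishes in $B$. ∎

## 6. Variation in tame directions

Fix two distinct fields $K_1,K_2$ as in Lemma 2.2. Let $\Sigma\subset\mathbf D$ consist of the zeros in $\mathbf D$ of $\mathcal L\mathcal L^{K_1}\mathcal L^{K_2}$, the zeros of $\mathcal F$ on branches where $\mathcal F\neq0$, and the twists of all these by $\varepsilon^{\pm1}$. It is finite.

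Choose $g$ so that $d_p(\chi^{\pm1})$ has no zero on $\Sigma$. This is possible because $\chi\neq\chi'$ on $G_{\mathbf Q_p}$, and all the other ratios of characters involved have infinite order.

### 6.1. Ultraprimes

Let $H\subset G_{\mathbf Q}$ be the subgroup acting trivially on $V,\varepsilon,\eta,K_1,K_2$. Multiplying by inertia elements, we may assume $\tau$ is trivial on $\eta,K_1,K_2$.

**Lemma 6.1.** (i) *The group $G_{\mathbf Q}/H$ has a central element $z$, trivial on $V$ and $\varepsilon$, with $\eta(z)\neq1$. It also has a central element $z'$, trivial on $T/\varpi$, with $\varepsilon(z')$ of infinite order.*

(ii) *Some $\tau_0$, trivial on $\varepsilon,\eta,K_1,K_2$, satisfies $\det(1-\tau_0\mid V)\neq0$.*

*Proof.* (i) Take $z$ as in Lemma 2.2. The Lie algebra of $G_{\mathbf Q}/H$ is a semisimple Galois module, so it has an invariant vector with $d\varepsilon\neq0$. Exponentiate a small multiple to get $z'$.

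(ii) The Zariski closure of $G_{\mathbf Q(\mu_{p^\infty})}$ in $\mathrm{Sp}(V)$ is reductive. So a generic element of the component of $\tau$ is semisimple, with fixed space of dimension at most one. That dimension is even, hence zero. ∎

By Sah's lemma, restriction to $H$ is injective on $H^1$ of any representation of $G_{\mathbf Q}/H$ on which $z$ or $z'$ acts by a scalar other than 1.

Fix a non-principal ultrafilter. An *ultraprime* is a sequence of primes $q_\nu$. Ours will satisfy $q_\nu\equiv1\bmod p^\nu$ and split in $K_1K_2$. We use the patched cohomology of [Swe, §2], obtained from ultraproducts modulo each power of $p$. Local and global duality pass to it, as does the consequence of Sah's lemma above. By Chebotarev's theorem we can prescribe the Frobenius of a new ultraprime on finitely many patched classes.

For a finite set $Q$ of ultraprimes, our elements of $\Lambda_{Q_\nu}$ have limits in the compact ring $\Lambda[[y_q:q\in Q]]$. We keep the same names for them. Divisibilities and the relations (2.1), (2.2) pass to the limit. Let $\log_q$ be the patched homomorphism to $\mathbf Z_p$ defined by $\Delta_q$.

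### 6.2. Removing the abelian zeros

**Lemma 6.2.** *There are a finite set $Q_0$ of ultraprimes with Frobenius in $\tau_0H$, and non-zero $a_q\in\mathbf Z_p$, one of them equal to $1$, with the following property. Put $1+y_q=(1+t)^{a_q}$. Then $\mathcal Z_{Q_0}(\chi^{\pm1})$ and $\mathcal Z_{Q_0}(\chi^{\mp1}\varepsilon)$ have order exactly $|Q_0|$ in $t$ at every $x\in\Sigma$.*

*Proof.* Put $l=\sum a_q\log_q$. Let $W$ be one of the finitely many odd characters $(\eta x)^{\pm2}\varepsilon^{\pm1}$. It is ramified at all primes dividing $pN_\eta$, and trivial at $Q_0$. So $H^1$ of (2.4) at $W$ contains $\bigoplus_{q\in Q_0}H^0(\mathbf Q_q,W)$. The order is $|Q_0|$ exactly when this is all of $H^1$ and cup product with $l$ is injective on it.

Equivalently, $\mathrm{Sel}_l(W)=0$. Here $\mathrm{Sel}_l(W)$ consists of the classes that are trivial at $pN_\eta$, multiples of $l$ at each $q\in Q_0$, and unramified elsewhere. The dual Selmer group has the same dimension.

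Start with one ultraprime and $a_q=1$. Suppose that $\mathrm{Sel}_l(W)$ and its dual contain non-zero classes $c$ and $c^*$. Add an ultraprime $q$ with Frobenius $\mathsf g\in\tau_0H$ and $l(\mathsf g)\neq0$, and replace $l$ by $l+a\log_q$.

At $a=0$ the condition at $q$ is the unramified one. By semicontinuity, for generic $a$ none of our Selmer groups grows. The group for $W$ shrinks if the derivative in $a$ of the local conditions pairs $c$ and $c^*$ non-trivially. By local duality this pairing is, up to a unit,
$$\frac{c(\mathsf g)\,c^*(\mathsf g)}{l(\mathsf g)}+\sum_{v\in Q_0}e_v\,\kappa_v(\mathsf g).$$
Here $\kappa_v$ is the Kummer class of $v$, and the $e_v$ are independent of $\mathsf g$.

Both $c$ and $c^*$ are non-zero on $H$, so some $h$ in its ultrapower has $c(h)c^*(h)\neq0$. Replace $\mathsf g$ by $\mathsf g[z,h^j]$. This does not change $l(\mathsf g)$ or $\kappa_v(\mathsf g)$. It changes $c(\mathsf g)$ and $c^*(\mathsf g)$ by non-zero multiples of $j$. So the pairing is non-zero for some $j$. Induct on $\sum_W\dim\mathrm{Sel}_l(W)$. ∎

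### 6.3. Primes in general position

Let $w$ run over the characters $x$, $x\varepsilon_{K_1}$, $x\varepsilon_{K_2}$ with $x\in\Sigma$. The Greenberg Selmer groups of $V\otimes\eta w$ and of its Tate dual $V\otimes(\eta w)^{-1}$ have the same dimension $s_w$. Choose bases $c_a$ and $c^*_a$. For $\tau_1,\dots,\tau_r\in\tau H$, evaluate cocycles in the line $V/(\tau-1)V$ and put
$$D_w(Y)=\sum_{|I|=s_w}\det(c_a(\tau_i))_{i\in I}\,\det(c^*_a(\tau_i))_{i\in I}\,Y^I,\qquad Y^I=\prod_{i\in I}Y_i.$$
Define $D_{w_0}$ in the same way when $w_0$ is the generic point of a branch modulo $\varpi$.

**Lemma 6.3.** *For large $r$ we can choose the $\tau_i$ so that:*

(a) *$D_{w_0}\neq0$ for every branch;*

(b) *each $D_w$ has all its coefficients non-zero;*

(c) *the $D_w$ with $s_w>0$ are pairwise non-proportional;*

(d) *$\kappa_p(\tau_1)\neq0$, where $\kappa_p$ is the Kummer class of $p$.*

*The $D_w$ with $s_w>0$ are then irreducible and involve every $Y_i$.*

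*Proof.* At $w_0$, restriction to $H$ is injective, using $z'$. By irreducibility, a non-zero class vanishes at $\tau h$ only for $h$ in a coset of index at least $p$. Two such cosets do not cover $H$. Choosing the $\tau_i$ one at a time gives (a), which is an open condition.

The representations $V\otimes(\eta w)^{\pm1}$ and $\mathbf Q_p(1)$ are irreducible and pairwise non-isomorphic. This follows from (Im) and from ramification at $N_\eta$ and in the $K_i$. So the values on $H$ of all the $c_a$, $c_a^*$ and $\kappa_p$ span the direct sum of their targets. In characteristic zero a spanning subgroup is Zariski dense, and so is the image of any open subset of $H$. Conditions (b)–(d) are non-empty Zariski open conditions once $r>\max s_w$.

A factorisation of $D_w$ would split the variables into two sets, with $|I\cap I_1|$ constant as $I$ runs over subsets of size $s_w$, where $I_1$ is the first set. This is impossible for $0<s_w<r$. ∎

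Choose ultraprimes $q_i$ with Frobenius $\tau_i$ on all these classes. Adjusting by inertia at $Q_0$, arrange that $l(\mathrm{Frob}_{q_i})=1$. From now on $Q=Q_0\cup\{q_1,\dots,q_r\}$, and we work in
$$R=\Lambda[[t,y_1,\dots,y_r]].$$

### 6.4. The divisibility

**Proposition 6.4.** *For $K\in\{K_1,K_2\}$ put*
$$\Pi_K=t\,y_1\cdots y_r\,d_\ell d_p\,\mathcal Z_Q(\chi)\mathcal Z_Q(\chi')\,\mathcal F_{K,Q}(\chi)\mathcal F_{K,Q}(\chi').$$
*Then $\mathcal L_{K,Q}(\chi)$ divides $\Pi_K^k\,\mathcal L_{K,Q}(\chi\varepsilon^{-1})$ in $R[1/p]$ for some $k$. The same holds with $\eta^{-1}$ in place of $\eta$.*

*Proof.* Suppose not. Then there is a height one prime $\mathfrak q$, containing neither $p$ nor $\Pi_K$, at which $\mathcal L_{K,Q}(\chi)$ has larger order than $\mathcal L_{K,Q}(\chi\varepsilon^{-1})$.

Let $X_1$ and $X_2$ be the eigenvalues of $\alpha^\vee(1+p)-1$ and $U_S^2U^{-1}-1$ on a family of type $\chi'$. Up to fixed units, $1+X_1$ and $1+X_2$ are the values of $(\chi'/\chi)_p$ at $1+p$ and at $p$. Modulo $\varpi$, the first is a non-constant function of the cyclotomic variable. By Lemma 6.3(d), the second is a non-constant function of $t$ and the $y_i$. So $(\varpi,X_1,X_2)$ has height at least 3, while $(\mathfrak q,\varpi)$ has height 2.

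Hence $X_1/p$ and $X_2/p$ are not both integral over $R/\mathfrak q$. By [dJ, Thm. 7.4.1], there is a $\overline{\mathbf Z}_p$-point $\mathsf x$ of $R/\mathfrak q$ at which $X_1$ or $X_2$ is non-zero modulo $p$. Moving $\mathsf x$ slightly, we may assume $\Pi_K(\mathsf x)\neq0$.

At level $Q_\nu$, let $a_\nu\in J$ and $a_\nu'\in J'$ lift the elements of Proposition 5.2. By Lemma 5.1, $a_\nu E$ and $a'_\nu E'$ are integral. Let $b_\nu$ be any Fourier coefficient of $\Theta(a'_\nu E')$. Since $U$ acts by a unit, Proposition 4.2(ii) shows that
$$p^Ca_\nu d_\ell\,\mathcal Z_{Q_\nu}(\chi)\,\mathcal L_{K,Q_\nu}(\chi\varepsilon^{-1})\,b_\nu\in\big(\mathcal L_{K,Q_\nu}(\chi)\big)$$
at every $p$-power level. This remains true after applying any $\mathcal O$-linear map $\overline{\mathbf Z}_p\to\mathcal O$ to $b_\nu$. Let the $p$-power level grow fast enough with $\nu$. Then every limit of such $b_\nu$ lies in $\mathfrak q$.

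The sequence $b_\nu$ was arbitrary. So for each $e$ and ultrafilter-many $\nu$, the specialisation $F_\nu$ of $a'_\nu E'$ at $\mathsf x$ is a $p$-adic form modulo $p^e$ killed by $\Theta$. By Proposition 4.2(i), one of its coefficients has valuation bounded independently of $e$ and $\nu$.

Take $e$ large, divide $F_\nu$ by a coefficient of least valuation, and reduce modulo $p$. We get an ordinary eigenform over $\overline{\mathbf Z}_p/p$ with a unit coefficient, killed by $\Theta$. Its coordinates over $\overline{\mathbf F}_p$ span a space as in Proposition 3.1. So $X_1(\mathsf x)\equiv X_2(\mathsf x)\equiv0\bmod p$, a contradiction. ∎

### 6.5. Initial forms

Let $\mu$ be the algebraic multiplicity of the eigenvalue 1 of $\tau$ on $V$. It is even, so $\mu\geq2$. Give $t$ weight 1 and each $y_i$ weight $\mu$, and put $Y_i=y_i/t^\mu$. Then $P_{q_i}$ has initial form $et^\mu$, with $e\neq0$ independent of $i$. The product of the $P_q$ over $Q_0$ has a constant term $e_0\neq0$.

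Let $\mathcal A$ be $\mathcal L$ or $\mathcal F$. For $I\subset\{1,\dots,r\}$, let $\delta_I(\mathcal A)\in\Lambda$ be the coefficient of $y^I$ in $\mathcal A_{\{q_i:i\in I\}}$. The monomials of $\mathcal A_Q$ that miss some $y_i$ are given by (2.1). All others are divisible by $y_1\cdots y_r$. By induction, $\mathcal A_Q$ has weight at least $\mu r$, and its part of that weight is $t^{\mu r}\mathcal A^\flat$, where
$$\mathcal A^\flat=e_0\sum_Ie^{r-|I|}\delta_I(\mathcal A)Y^I\in\Lambda[Y],\qquad\delta_\emptyset(\mathcal A)=\mathcal A.\tag{6.1}$$
The same applies to the twists by $\varepsilon_{K_i}$ and to $\eta^{-1}$.

The Euler factors of $\mathcal Z_Q$ all vanish at $t=y=0$. The same induction shows that $\mathcal Z_Q$ has unweighted order at least $|Q|$. As $\mu\geq2$, its part of weight $|Q|$ is found by setting the $y_i$ to zero. The Euler factor at $q_i$ then begins with $\pm2t$. By Lemma 6.2, the initial form of each abelian factor in $\Pi_K(\chi^{\pm1})$ is $t^{|Q|}$ times an element of $\Lambda[1/p]$ with no zero on $\Sigma$.

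**Lemma 6.5.** *Normalise the generators of the $\Delta_{q_i}$ by a fixed generator of $\mathbf Z_p(1)$. At each $w$ and $w_0$, the lowest homogeneous part in $Y$ of $\mathcal F^\flat$ is a non-zero multiple of $D_w$. At $w_0$ we omit the constants $e_0,e$ from* (6.1).

*Proof.* Let $\Phi$ be the matrix of $C_\emptyset$ at $w$. Its kernel is spanned by the $c_a$, and its cokernel is dual to the span of the $c^*_a$. By (2.3), the matrix for the primes in $I$ at $y=0$ is block triangular. Its diagonal blocks are $\Phi$ and $|I|$ copies of $1-\tau$.

Each $1-\tau$ has a one-dimensional kernel, spanned by a vector $v$. The corresponding $|I|$ columns vanish at $y=0$. To compute $\delta_I$ we replace them by their linear terms. Eliminating the invertible parts of the $1-\tau$ leaves a matrix
$$\begin{pmatrix}\Phi&\mathsf B\\ \mathsf C&*\end{pmatrix}$$
with $|I|$ extra rows and columns. Its determinant vanishes if $|I|<s_w$. If $|I|=s_w$, it is a non-zero constant, independent of $I$, times $\det(\mathsf C|_{\ker\Phi})\det(\mathsf B\bmod\mathrm{im}\,\Phi)$.

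The map $\mathsf C$ is localisation, $c\mapsto(c(\tau_i))_i$. The $i$-th column of $\mathsf B$ is the boundary of the local class $(\sum_jy_j\log_{q_j})\cup v$ at $q_i$. By local duality it pairs with the unramified class $c^*$ to give $\pm y_i\langle v,c^*(\tau_i)\rangle$. ∎

The form $D_w$ is symmetric in a representation and its Tate dual. So the same statement holds for $\mathcal F^\flat(\chi^{-1})$ at $w$.

## 7. The main conjecture

### 7.1. The twisted case

**Theorem 7.1.** *Let $\eta$ have order $p$, and suppose that $\mathcal L$ has a zero on a given branch. Then on that branch $\mathcal L=u\mathcal F$, where $u\in\Lambda$ is a unit in $\Lambda[1/p]$.*

*Proof.* On each branch $\Lambda[1/p][Y]$ is factorial. Let $h$ be an irreducible factor of $\mathcal L^\flat$ vanishing at a point $(x,0)$. Then $x\in\Sigma$. We claim that $h$ divides $\mathcal F^\flat$ and involves every $Y_i$.

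Put $h_i(\chi,Y)=h(\chi\varepsilon^i,Y)$, which vanishes at $(x\varepsilon^{-i},0)$. Take initial forms in Proposition 6.4 for $K_1$. If $h_i$ divides $\mathcal L_{K_1}^\flat$, then either $h_{i+1}$ does too, or $h_i$ divides the initial form of $\Pi_{K_1}$. The function $\mathcal L_{K_1}^\flat(\chi,0)$ has finitely many zeros. So the second case occurs for some $i\geq0$ with $x\varepsilon^{-i}$ a zero of $\mathcal L\mathcal L^{K_1}$.

The polynomial $h_i$ divides no monomial, since $h_i(\chi,0)\neq0$. The factors $d_\ell$, $d_p$ and the abelian factors have no zero on $\Sigma$. So $h_i$ divides $\mathcal F_{K_1}^\flat(\chi)$ or $\mathcal F_{K_1}^\flat(\chi')$.

Evaluate at $x\varepsilon^{-i}$ and use Lemmas 6.3 and 6.5. We find that $h(x,Y)\neq0$, and that its lowest homogeneous part is proportional to $D_w$, with $s_w>0$. Here
$$w=x\varepsilon^{-i}\varepsilon_{K_1}^j\ \text{ in the first case},\qquad w=x\varepsilon^{-i-1}\varepsilon_{K_1}^j\ \text{ in the second}.$$

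Now apply Proposition 6.4 to $\eta^{-1}$ and $K_2$, invert $\chi$, and use (2.2). The same argument runs in the opposite direction. It shows that this lowest part is proportional to $D_{w'}$, with $w'=x\varepsilon^{i'}\varepsilon_{K_2}^{j'}$ and $i'\geq0$. Lemma 6.3(c) gives $w=w'$, so $w=x$. Thus $i=0$ and $h\mid\mathcal F^\flat$. Since $D_x$ involves every $Y_i$, so does $h$. This proves the claim.

By hypothesis such an $h$ exists. Both $\mathcal L^\flat$ and $\mathcal F^\flat$ have degree at most one in each $Y_i$. Hence $\mathcal L^\flat=ah$ and $\mathcal F^\flat=bh$ with $a,b\in\Lambda[1/p]$.

A prime factor of $a$ would contradict the claim, so $a$ is a unit. By Lemma 6.5, $b$ has no zero on $\Sigma$. In particular $b\neq0$, and so $\mathcal F\neq0$. Every zero of $b$ is then a zero of $\mathcal F$, and would lie in $\Sigma$. So $b$ is a unit too.

Put $u=a/b$. By (6.1), $\delta_I(\mathcal L)=u\,\delta_I(\mathcal F)$ for every $I$. Taking $I=\emptyset$ gives $\mathcal L=u\mathcal F$. By Lemmas 6.3(a) and 6.5, some $\delta_I(\mathcal F)$ is non-zero modulo $\varpi$. Since $\delta_I(\mathcal L)\in\Lambda$, we get $u\in\Lambda$. ∎

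### 7.2. Proof of Theorem A

We return to the untwisted elements of §§2.2–2.3, and fix a branch $\mathcal O[[X]]$, with $\mathcal O$ containing a primitive $p$-th root of unity $\zeta$.

Choose an infinite set of primes $q\nmid N_\pi$ whose Frobenius is trivial on $T/\varpi$, and with $v_p(q-1)$ equal to a fixed positive integer. Modulo $\varpi$ and the tame variables, every $P_q$ is then a unit times $X^d$, for a fixed $d>0$. So $P_q$ is invertible over the $\varpi$-adic completion $\mathcal B$ of $\mathcal O[[X]][1/X]$.

Choose a character $\eta_q$ of order $p$ of each $\Delta_q$, and put $\eta_I=\prod_{q\in I}\eta_q$. For $\mathcal A\in\{\mathcal L,\mathcal F\}$ let
$$\mathcal A^*(I)=\Big(\mathcal A_I\Big/\prod_{q\in I}P_q\Big)(\eta_I)\in\mathcal B.$$
By (2.1), the elements $\mathcal A_I/\prod P_q\in\mathcal B[\Delta_I]$ are compatible under projection. Inclusion–exclusion therefore gives
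$$\mathcal A^*(I)=\sum_{I'\subset I}k_{I'},\qquad k_\emptyset=\mathcal A_\emptyset,\qquad k_{I'}\in(\zeta-1)^{|I'|}\mathcal B,$$
where $k_{I'}$ does not depend on $I$.

Put $\mathfrak N_e=p^e\mathcal B+X^e\mathcal O[[X]]$, with $e$ so large that $\mathcal L_\emptyset\notin\mathfrak N_e$. If $|I'|\geq(p-1)e$, then $k_{I'}\in\mathfrak N_e$. For smaller $I'$, the pole of $k_{I'}$ modulo $p^e$ has bounded order. So $k_{I'}$ takes finitely many values modulo $\mathfrak N_e$.

By Ramsey's theorem there is an infinite set of our primes on which $k_{I'}\bmod\mathfrak N_e$ depends only on $|I'|$, for both choices of $\mathcal A$. Take a subset $I$ of size $p^b$, with $b$ so large that $p^e$ divides $\binom{p^b}{j}$ for $0<j<(p-1)e$. Then
$$\mathcal L^*(I)\equiv\mathcal L_\emptyset,\qquad\mathcal F^*(I)\equiv\mathcal F_\emptyset\pmod{\mathfrak N_e}.\tag{7.1}$$

We claim that $\mathcal L_I(\eta_I)$ has a zero. Otherwise it is $\varpi^c$ times a unit of $\mathcal O[[X]]$. By (7.1), $p^e\nmid\varpi^c$. The coefficient of $X^{-d|I|}$ in $\mathcal L^*(I)$ is $\varpi^c$ times a unit, and this contradicts (7.1).

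Theorem 7.1 now gives $\mathcal L^*(I)=u_e\mathcal F^*(I)$, where $u_e$ is a power of $\varpi$ times a unit of $\mathcal O[[X]]$. By (7.1),
$$\mathcal L_\emptyset\equiv u_e\mathcal F_\emptyset\pmod{(p^e,X^e)}.$$
Let $u$ be a limit point of the $u_e$. Then $\mathcal L_\emptyset=u\mathcal F_\emptyset$. Since $\mathcal L_\emptyset\neq0$, both $u$ and $\mathcal F_\emptyset$ are non-zero. A non-zero limit of powers of $\varpi$ times units has the same form. By §2.3, this proves Theorem A. ∎

### 7.3. Proofs of the corollaries

Let $\chi$ be critical. Since $\pi_p$ is tempered, the gamma factors in Proposition 2.1 are finite and non-zero. For the same reason, Greenberg's local condition at $\chi$ agrees with that of Bloch–Kato. So $\mathcal L_\emptyset(\chi)\neq0$ exactly when $L(\pi\otimes\chi,\frac12)\neq0$, and $\mathcal F_\emptyset(\chi)\neq0$ exactly when $H^1_f(\mathbf Q,V\otimes\chi)=0$. Corollary B follows.

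By [NT], $\mathrm{Sym}^{2n-1}f$ is cuspidal automorphic. It is symplectic, with $\lambda_n-\lambda_{n+1}=k-2>0$, and it is ordinary when $f$ is. For large $p$, the image of $G_{\mathbf Q(\mu_{p^\infty})}$ on the representation of $f$ contains a conjugate of $\mathrm{SL}_2(\mathbf Z_p)$ [Rib]. If also $p>2n$, then (Im) holds with $\tau=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. This proves Corollary C. ∎
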